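\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\O{{\mathcal O}}
\def\E{{\mathcal E}}
\def\V{{\mathcal V}}
\def\M{{\mathcal M}}
\def\Acr{A_{\mathrm{cris}}}
\def\Bcr{B_{\mathrm{cris}}}
\def\BdR{B_{\mathrm{dR}}}
\def\ol{\overline}
\def\wt{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}

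\begin{document}

\title[$p$-divisible groups over $p$-root closed rings]{$p$-divisible groups and crystalline local systems over $p$-root closed rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify $p$-divisible groups in terms of crystalline local systems over every $p$-complete, $p$-torsion free ring which is $p$-root closed, and in particular over every normal one. There is no hypothesis of finiteness, regularity or small ramification. We also determine when a compatible family of $p$-divisible groups over the perfectoid algebras of such a ring descends to the ring itself.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be any prime. Our purpose is to decide which $p$-adic local systems are Tate modules of $p$-divisible groups when the base is a normal $p$-adic ring, possibly singular and possibly non-noetherian.

We start from the classical case. Here full faithfulness is due to Tate \cite{Tate}. The description of the image was conjectured by Fontaine and is due to Breuil \cite{Breuil} and Kisin \cite{Kisin}.

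\begin{thm}[Tate, Breuil, Kisin]\label{T:classical}
Let $K/\Q_p$ be a complete discretely valued field with perfect residue field. The Tate module identifies $p$-divisible groups over $\O_K$ with Galois stable lattices in crystalline representations with Hodge--Tate weights in $\{0,1\}$.
\end{thm}

Imperfect residue fields were treated by Brinon--Trihan \cite{BT}. Over smooth $\O_K$-algebras the statement survives when the ramification index is less than $p-1$, by Liu--Moon \cite{LM}, but it is false in general \cite{VZ, DLMS}. Moon \cite[Question 1.2]{Moon} asked which crystalline representations do occur. We answer this question for a much larger class of rings.

A $p$-torsion free ring $R$ is \emph{$p$-root closed} if it contains every $a\in R[1/p]$ with $a^p\in R$. This holds whenever $R$ is integrally closed in $R[1/p]$. So the class contains all normal rings flat over $\Z_p$, and the rings of integral elements of all uniform Banach $\Q_p$-algebras.

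Following Faltings \cite{Faltings}, a \emph{minuscule crystalline local system} over $R$ consists of a $\Z_p$-local system $T$ on $\Spec R[1/p]$, an $F$-isocrystal $\E$ over $R/p$ with a one-step filtration $\Fil$ over $R[1/p]$, and a comparison isomorphism over $\Bcr$ (Definition \ref{D:crys}). Let $x\colon R\to V$ be a map to a $p$-complete valuation ring with algebraically closed fraction field of characteristic $0$. Let $\sigma\colon V\to\kappa$ be a map to a perfect field of characteristic $p$. The Scholze--Weinstein classification provides a Dieudonn\'e lattice $M_{x,\sigma}$ in the fiber of $\E$ at $\sigma\circ x$. We call the local system \emph{specializable} if $M_{x,\sigma}$ depends only on $\sigma\circ x$. Informally, points in the same residue tube must have the same reduction. Our main theorem says that this necessary condition is the only one.

\begin{thm}\label{T:main}
Let $R$ be a $p$-complete, $p$-torsion free, $p$-root closed ring. The category $\BT(R)$ of $p$-divisible groups over $R$ is equivalent to the category of specializable minuscule crystalline local systems over $R$.
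\end{thm}

The condition disappears for groups of dimension one, and in the finite type case it involves only classical points.

\begin{cor}\label{C:main}
Let $R$ be $p$-complete, $p$-torsion free and integrally closed in $R[1/p]$. Let $\V$ be a minuscule crystalline local system over $R$.
\begin{enumerate}
\item If $\Fil$ has rank $\le 1$ or corank $\le 1$, then $\V$ comes from a $p$-divisible group over $R$.
\item Suppose that $R$ is topologically of finite type over $\O_K$, with $K$ as in Theorem \ref{T:classical}. Then $\V$ comes from a $p$-divisible group over $R$ if and only if any two $\O_K$-algebra maps $R\to\O_{K^{\mathrm{alg}}}$ which agree modulo the maximal ideal give the same Dieudonn\'e lattice.
\end{enumerate}
\end{cor}

Behind Theorem \ref{T:main} is a descent theorem. Over a perfectoid ring, $p$-divisible groups correspond to minuscule Breuil--Kisin--Fargues modules \cite{Lau2, SW2}, and Ito \cite{Ito} proved that they satisfy $p$-complete arc-descent. Descent from perfectoid rings to a normal ring fails (Example \ref{E:cone}). We show that the whole obstruction lies in the filtered $F$-isocrystal $\E(X)$ of a $p$-divisible group $X$, which is an isogeny invariant.

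\begin{thm}\label{T:descent}
Let $R$ be as in Theorem \ref{T:main}. The functor
\[
\BT(R)\to\lim_{A}\BT(A),
\]
where $A$ runs over the perfectoid $R$-algebras, is fully faithful. A family $(X_A)$ lies in its essential image if and only if there are a filtered $F$-isocrystal $\E$ over $R$ and isomorphisms $\E(X_A)\cong\E_A$, natural in $A$, which respect the filtrations when $A$ is $p$-torsion free.
\end{thm}

\begin{rem}
There are classifications of $p$-divisible groups by integral semilinear objects, due to Ansch\"utz--Le Bras \cite{AL} over quasi-syntomic rings and to Gardner--Madapusi \cite{GM} and Hoff--Lau \cite{HL} in general. They do not by themselves say which local systems occur. Over smooth $\O_K$-algebras, combining \cite{AL} with \cite{DLMS, GR} turns that question into the local freeness of a prismatic $F$-crystal; see also \cite[Section 5]{MY}. To our knowledge, no criterion was available over general normal rings, even noetherian ones. Gerth \cite{Gerth} classifies analytic $p$-divisible groups in families, which live on the generic fiber only.
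\end{rem}

The proof has two main steps. First we show that an $F$-isocrystal over an arbitrary $\F_p$-algebra comes from a $p$-divisible group $Y$ as soon as it does so over the perfection. For schemes of finite type, compare de Jong \cite{dJ}. We use the observation of Faltings \cite[Section VII]{Faltings} and Vasiu \cite[Section 3]{Vasiu} that a connection compatible with Frobenius solves a system of Artin--Schreier equations.

We then look for the required group in the Rapoport--Zink space of $Y$, as Scholze--Weinstein \cite{SW} did to reprove Theorem \ref{T:classical}. Our ring need not have a flat perfectoid cover, and we do not assume an Ax--Sen--Tate theorem for it. Instead, the Hodge filtration brings the group down from a perfectoid cover to a finite cover, and a trace argument finishes the descent. The specialization of lattices along products of valuation rings is in the spirit of Gleason \cite{Gleason} and Pappas--Rapoport \cite{PR}.

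Section \ref{S:prelim} sets up crystalline local systems and their lattices. Section \ref{S:charp} contains the result in characteristic $p$. Theorems \ref{T:main} and \ref{T:descent} are proved in Section \ref{S:proofs}. In Section \ref{S:spec} we deduce Corollary \ref{C:main} and give examples showing the role of the hypotheses.

\section{Preliminaries}\label{S:prelim}

From now on, $R$ is a $p$-complete, $p$-torsion free ring. For any ring $B$, we write $\ol B$ for the perfection $\varinjlim_F B/p$. If $B$ is $p$-complete, then $\BT(B)=\lim_n\BT(B/p^n)$. All rings are tacitly bounded by a suitable large cardinal.

\subsection{Test rings and $p$-root closed rings}

The letter $C$ denotes a complete algebraically closed non-archimedean extension of $\Q_p$. A \emph{test ring} is a product $S=\prod_i\O_{C_i}$; it is perfectoid. A map $B\to S$ is a \emph{test cover} if every map $B\to\O_C$ induces the same valuation on $B$ as one of the maps $B\to\O_{C_i}$. Every ring has a test cover.

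Let $T$ be a $\Z_p$-local system or a finite locally constant sheaf on $\Spec R[1/p]$. For a test ring $S$ over $R$, let $T(S)$ denote its sections over $S[1/p]$. We have $T(S)=\prod_iT(\O_{C_i})$, because a finite $R[1/p]$-algebra is generated by elements integral over $R$. In particular, $\Z_p(S)=\prod_i\Z_p\subset W(S^\flat)$.

\begin{lem}\label{L:sections}
A family of elements of $T(S)$ which is natural in the test ring $S$ comes from a unique global section of $T$.
\end{lem}

\begin{proof}
We may assume that $T$ is finite. By \cite[Corollary 6.17]{BM}, the functor $B\mapsto H^0(\widehat B[1/p],T)$ satisfies descent for maps along which all rank one $p$-adic valuations extend. Apply this to a test cover $R\to S$ and to a test cover of $S\otimes_RS$.
\end{proof}

\begin{lem}\label{L:root}
Assume that $R$ is $p$-root closed, and let $R\to S$ be a test cover.
\begin{enumerate}
\item The maps $R[1/p]\to S[1/p]$ and $\ol R\to\ol S$ are injective.
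\item If $a\in R[1/p]\cap S$ and the image of $a$ in $\ol S$ lies in $\ol R$, then $a\in R$. In particular, $R[1/p]\cap pS\subset R$.
\item The $p$-completed polynomial ring $\widehat{R[s]}$ is $p$-root closed.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $a\in R[1/p]$ maps into $\sqrt{pS}$. Its spectral radius is then less than $1$ by \cite[Theorem 1.3.1]{Berkovich}. So $a^{p^k}\in pR$ for large $k$, and therefore $a\in\sqrt{pR}\subset R$. This proves (1), since $R$ contains no nonzero $\Q_p$-subspace.

For (2), choose $k$ and $r\in R$ with $a^{p^k}-r\in\sqrt{pS}$. Then $a^{p^k}\in R$, and so $a\in R$.

For (3), let $f=\sum a_js^j$ satisfy $f^p\in\widehat{R[s]}$. The Gauss norms are multiplicative, so $a_j\in S$. Modulo $pS$, the element $a_j^p$ is a coefficient of $f^p$. Hence $a_j^p\in R$ by (2), and $a_j\in R$.
\end{proof}

For a finite \'etale $R[1/p]$-algebra $L$, let $R_L$ be the integral closure of $R$ in $L$. The next lemma is a standard construction of Faltings and Colmez.

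\begin{lem}\label{L:tower}
Assume that $R$ is $p$-root closed. Then every $R_L$ is $p$-complete. There is a filtered system of finite \'etale $R[1/p]$-algebras $L$, free of positive rank and with faithfully flat transition maps, such that the $p$-completion of $\varinjlim R_L$ is perfectoid.
\end{lem}

\begin{proof}
Let $R^+$ be the integral closure of $R$ in $R[1/p]$. It is $p$-complete, since $pR^+\subset R$ by Lemma \ref{L:root}. The trace form of $L$ is perfect. So there are $c\ge0$ and finitely many $e_j,f_j\in R_L$ with $p^cb=\sum\Tr(be_j)f_j$ for all $b\in L$. Traces of integral elements are integral. Thus multiplication by $p^c$ on $R_L$ factors through a finite free $R^+$-module, and the $p$-torsion free module $R_L$ is $p$-complete.

For $a\in R_L$, the polynomial $u^{p^2}-pu-a$ defines a finite \'etale $L$-algebra, as its derivative is $-p(1-pu^{p^2-1})$. Adjoin a $p$-th root $\varpi$ of $p$, then a root of each such polynomial, and repeat countably often. The resulting ring $R_\infty=\varinjlim R_L$ has surjective Frobenius $R_\infty/\varpi\to R_\infty/p$. This map is injective because $R_\infty$ is integrally closed in $R_\infty[1/p]$. Now use \cite[Lemma 3.10]{BMS}.
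\end{proof}

A \emph{point} of a ring $B$ is a map $x\colon B\to V$ to a $p$-complete, $p$-torsion free valuation ring with algebraically closed fraction field $C$. Then $\mathfrak m_C\subset V\subset\O_C$, and $\ol V$ is a valuation ring of the residue field of $C$. A \emph{reduction} of $x$ is a map $\sigma\colon V\to\kappa$ to a perfect field of characteristic $p$.

\begin{lem}\label{L:lift}
Let $B$ be $p$-torsion free, and let $B\to U$ be a map to a valuation ring of characteristic $p$. After an extension of $U$, it factors through a point of $B$. If $U$ is a field, the extension can be taken to be a field.
\end{lem}

\begin{proof}
Let $\mathfrak p$ be the kernel and $\mathfrak q\subset\mathfrak p$ a minimal prime, so that $p\notin\mathfrak q$. Choose a valuation ring $V_0$ with algebraically closed fraction field which dominates $(B/\mathfrak q)_{\mathfrak p}$ and whose residue field contains $U$ as a $B$-algebra. Extend $U$ to a valuation ring of this residue field. The $p$-completion of its preimage in $V_0$ is the required point.
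\end{proof}

\subsection{$F$-isocrystals}

Let $R_0$ be an $\F_p$-algebra. A \emph{thickening} of $R_0$ is a triple $(B,I,z)$. Here $B$ is $p$-complete and $p$-torsion free, $I$ is an ideal containing $p$ and stable under divided powers, and $z\colon R_0\to B/I$ is a ring map. An \emph{isocrystal} $\E$ assigns functorially to each thickening a finite projective $B[1/p]$-module $\E(B)$, compatibly with base change. Replacing $z$ by $z\circ F$ defines $F^*\E$. An \emph{$F$-isocrystal} is an isocrystal with an isomorphism $\Phi\colon F^*\E\to\E$. Locally free $F$-crystals up to isogeny give examples, as do convergent $F$-isocrystals on varieties.

A \emph{filtered $F$-isocrystal over $R$} is an $F$-isocrystal $\E$ over $R/p$ together with a direct summand $\Fil\subset\E(R)$. For a $p$-divisible group $X$, let $\D(X)$ be its contravariant Dieudonn\'e crystal \cite{BBM}, and put $\E(X)=\D(X)[1/p]$. If $X$ is defined over $R$, we equip $\E(X)$ with the Hodge filtration.

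For a test ring $S$, the ring $\Acr(S)$ is the initial thickening of $S/p$. So $F$-isocrystals over $S/p$ are the same as finite projective $\varphi$-modules over $\Bcr^+(S)=\Acr(S)[1/p]$. Likewise, $W(U)$ is the initial thickening of a perfect ring $U$.

A \emph{lattice} in a finite projective $W(U)[1/p]$-module $N$ is a finite projective $W(U)$-submodule $M$ with $M[1/p]=N$. An element of $W(U)[1/p]$ is integral if and only if finitely many of its Teichm\"uller coefficients vanish. Hence an inclusion of lattices can be tested after an injective map of perfect rings, or over the residue fields of $U$. Moreover, two lattices differ on a quasi-compact open subset of $\Spec U$. A lattice $M\subset\E(W(U))$ is a \emph{Dieudonn\'e lattice} if $pM\subset\Phi(\varphi^*M)\subset M$.

We will use the following known results.

\begin{thm}\label{T:known}\leavevmode
\begin{enumerate}
\item \textup{(Gabber, Lau \cite[Theorem 6.4]{Lau})} Over a perfect ring, $\D$ is an anti-equivalence from $p$-divisible groups to $F$-isocrystals with a Dieudonn\'e lattice.
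\item \textup{(\cite[Theorem A]{SW})} For a test ring $S$, the functor $X\mapsto\E(X)$ is fully faithful on $p$-divisible groups over $S/p$ up to isogeny.
\item \textup{(\cite[Theorem B]{SW})} The functor $X\mapsto(T_pX,\Lie X\otimes C(1))$ is an equivalence from $\BT(\O_C)$ to the category of finite free $\Z_p$-modules $T$ with a subspace of $T\otimes C$.
\end{enumerate}
\end{thm}

\subsection{Crystalline local systems}

Let $S$ be a test ring and $\varepsilon\in S^\flat$ a system of primitive $p$-power roots of unity. Put $\mu=[\varepsilon]-1$, $t=\log[\varepsilon]$ and $\Bcr(S)=\Bcr^+(S)[1/t]$. The elements $\mu$ and $t$ generate the same ideal of $\Bcr^+(S)$. They are non-zero divisors, because $\Acr(S)$ embeds into $\prod_i\Acr(\O_{C_i})$, as one checks modulo $p$.

\begin{defn}\label{D:crys}
A \emph{minuscule crystalline local system} over $R$ is a tuple $\V=(T,\E,\Fil,\alpha)$. Here $T$ is a $\Z_p$-local system on $\Spec R[1/p]$ and $(\E,\Fil)$ is a filtered $F$-isocrystal over $R$. The datum $\alpha$ is a family of $\varphi$-equivariant isomorphisms
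\[
\alpha_S\colon\E(\Acr(S))[1/t]\overset{\sim}{\to}T^\vee(S)\otimes_{\Z_p(S)}\Bcr(S),
\]
natural in the test ring $S$ over $R$. We require $\alpha$ to respect filtrations in the following sense. For a map $R\to\O_C$, put $\Xi=\E(\Acr(\O_C))\otimes\BdR^+$, and let $\Xi^1\subset\Xi$ be the preimage of $\Fil\otimes C\subset\Xi/t\Xi$. Then
\begin{equation}\label{eq:fil}
\alpha(\Xi^1)=T^\vee(\O_C)\otimes t\BdR^+.
\end{equation}
A morphism $\V\to\V'$ is a pair of maps $T\to T'$ and $\E'\to\E$ compatible with all the data.
\end{defn}

For $R$ smooth over $\O_K$, a local system which is crystalline in the sense of \cite{Faltings}, with weights in $\{0,1\}$, gives such a tuple. One pulls back the comparison isomorphism from the universal cover. Galois equivariance, applied to each factor of $S$, shows that the result is independent of choices.

A $p$-divisible group $X$ over $R$ also gives such a tuple, denoted by $\V(X)$. Indeed, $T_pX(S)=\Hom_S(\Q_p/\Z_p,X)$, and applying $\D$ defines $\alpha_S$. Dual bases of the Tate modules of $X$ and $X^\vee$ give maps $(\Q_p/\Z_p)^h\to X_S\to\mu_{p^\infty}^h$ with composite $\varepsilon$. This composite induces $\pm t$ on Dieudonn\'e modules \cite[Section 4.2]{SW}, so $\alpha_S$ is invertible. By \cite[Proposition 5.1.6]{SW}, condition \eqref{eq:fil} holds, and the image of $\Xi$ in $(T_pX)^\vee\otimes C$ is the annihilator of $\Lie X\otimes C(1)$.

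The following lemma is a variant of \cite[Th\'eor\`eme 5.3.7]{Fontaine}.

\begin{lem}\label{L:poles}
Let $H$ be a finite projective $\varphi$-module over $\Bcr^+(S)$, and let $g\in H[1/t]$ be fixed by $\varphi$. If $g$ lies in $H\otimes\BdR^+(C_i)$ for every factor $\O_{C_i}$ of $S$, then $g\in H$.
\end{lem}

\begin{proof}
We first claim that if $a\in\Acr(S)$ and $\theta(\varphi^m(a))=0$ for all $m\ge0$, then $\varphi(a)\in t\Bcr^+(S)$. Put $\xi=\mu/\varphi^{-1}(\mu)$ and $\eta=\mu^{p-1}/p$. Then $\varphi(\xi)=p(\eta+b)$ with $b\in W(S^\flat)$, and $\eta\in\Acr(S)$. Write $a=\sum a_n\xi^n/n!$ with $a_n\in W(S^\flat)$ tending $p$-adically to $0$. Expanding $\varphi(a)$, we get
\[
\varphi(a)=c+\eta a',\qquad c\in W(S^\flat),\quad a'\in\Acr(S).
\]
All the maps $\theta\circ\varphi^m$ kill $\eta$, and hence they kill $c$. By \cite[Lemma 3.23]{BMS}, applied to each factor, $\mu$ divides $c$. The claim follows.

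Now suppose that $v=t^ng\in H$ with $n\ge1$. Then $\theta(v)=0$, since this holds on each factor. Realize $H$ as a summand of a free module, and let $a_j$ be the coordinates of $v$. The isomorphism $(\varphi^m)^*H\cong H$ sends $1\otimes v$ to $p^{mn}v$, so $\theta(\varphi^m(a_j))=0$ for all $m\geq 0$. The claim gives $1\otimes v\in t\varphi^*H$, that is, $v\in tH$. We conclude by descending induction on $n$.
\end{proof}

\begin{prop}\label{P:test}
Let $\V$ be a minuscule crystalline local system over $R$ and $S$ a test ring over $R$. The data $(T(S),\E_S,\Fil_S,\alpha_S)$ are those of a $p$-divisible group $X_S$ over $S$. Every morphism between such data comes from a unique homomorphism. In particular, $X_S$ is canonical and compatible with base change in $S$.
\end{prop}

\begin{proof}
A $p$-divisible group over $S$ is the same as a family of $p$-divisible groups of bounded height over the $\O_{C_i}$. By \eqref{eq:fil}, the lattice $\alpha(\Xi)$ at the $i$-th factor is the preimage of a subspace of $T^\vee(\O_{C_i})\otimes C_i$. So Theorem \ref{T:known} (3) gives a group $X_S$ with Tate module $T(S)$ and with the same $\BdR^+$-lattices as $\V$.

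The two comparison isomorphisms identify $\E(\Acr(S))[1/t]$ with $\E(X_S)(\Acr(S))[1/t]$. By Lemma \ref{L:poles}, this identification and its inverse are defined over $\Bcr^+(S)$. They respect the filtrations by \eqref{eq:fil}. The assertion on morphisms follows from Theorem \ref{T:known} (3), as $t$ is a non-zero divisor.
\end{proof}

\subsection{Specialization of lattices}

\begin{lem}\label{L:extend}
Let $U_i$ be perfect valuation rings with fraction fields $k_i$, and put $U=\prod U_i$ and $k=\prod k_i$. Let $N$ be a finite projective $W(U)[1/p]$-module. Every lattice $M'$ in $N\otimes W(k)[1/p]$ is induced by a unique lattice in $N$, namely $N\cap M'$.
\end{lem}

\begin{proof}
Uniqueness follows from $W(U)=W(U)[1/p]\cap W(k)$. For existence, choose $N''$ such that $N\oplus N''$ is free. Over $W(k)$, the projection of the standard lattice is a lattice in the base change of $N''$. Intersections commute with direct sums, so we may assume that $N$ is free. Then $M'$ gives a $k_i$-point of one bounded closed subscheme of the Witt vector affine Grassmannian for every $i$. This subscheme is the perfection of a projective scheme \cite[Theorem 8.3]{BS}, so these points extend to $U_i$. The resulting lattices are uniformly bounded, and we take their product.
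\end{proof}

Let $\V$ be a minuscule crystalline local system, and let $x\colon R\to V\subset\O_C$ be a point. The Dieudonn\'e module of the special fiber of $X_{\O_C}$ extends, by Lemma \ref{L:extend}, to a lattice $M_x\subset\E(W(\ol V))$. It is compatible with maps $V\to V'$ of points. For a reduction $\sigma\colon V\to\kappa$, we put
\[
M_{x,\sigma}=M_x\otimes W(\kappa)\subset\E(W(\kappa)).
\]
We say that $\V$ is \emph{specializable} if $M_{x,\sigma}=M_{x',\sigma'}$ whenever $\sigma\circ x=\sigma'\circ x'$. This holds for $\V(X)$, since then $M_x=\D(X)(W(\ol V))$.

\begin{prop}\label{P:lattice}
If $\V$ is specializable, there is a unique lattice $\ol M\subset\E(W(\ol R))$ which induces every $M_x$. It is a Dieudonn\'e lattice, and it induces $\D(X_S)(W(\ol S))$ for every test ring $S$ over $R$.
\end{prop}

\begin{proof}
Choose points $x_i\colon R\to V_i\subset\O_{C_i}$ representing all valuations on $R$ defined by points. Put $S^+=\prod V_i$ and $S=\prod\O_{C_i}$, and let $k_i$ be the residue field of $C_i$. By Lemma \ref{L:lift}, $\ol R\to\ol{S^+}$ is a $v$-cover. We have
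\[
\ol{S^+}=\ol S\times_{\prod k_i}\prod\ol{V_i},
\]
and $\ol S\to\prod k_i$ is surjective. By Lemma \ref{L:extend} and Milnor patching, $\D(X_S)(W(\ol S))$ is induced by a lattice $M^+$ over $W(\ol{S^+})$. Any point $y\colon S^+\to V\subset\O_C$ extends to a map $S\to\O_C$, because $pS\subset S^+$. So $y^*M^+=M_{y|_R}$ by the uniqueness in Lemma \ref{L:extend}. Up to here we have not used specializability.

By Lemma \ref{L:lift}, every fiber of $M^+$ is, after a field extension, of the form $M_{x,\sigma}$. Hence the two pullbacks of $M^+$ to $\ol{S^+}\otimes_{\ol R}\ol{S^+}$ agree. By $v$-descent \cite[Theorem 4.1]{BS}, $M^+$ descends to a lattice $\ol M$. It is a Dieudonn\'e lattice since $\ol R\to\ol S$ is injective. The other assertions can be checked over fields, where they follow from Lemma \ref{L:lift} and specializability.
\end{proof}

\section{$F$-isocrystals over arbitrary $\F_p$-algebras}\label{S:charp}

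This section is devoted to the following theorem, in which the ring need not be reduced or $F$-finite.

\begin{thm}\label{T:charp}
Let $\E$ be an $F$-isocrystal over an $\F_p$-algebra $R_0$. If $\E(W(\ol{R_0}))$ contains a Dieudonn\'e lattice $\ol M$, then $\E\cong\E(Y)$ for some $p$-divisible group $Y$ over $R_0$.
\end{thm}

We will lift $\E$ to a Dieudonn\'e crystal over an ind-smooth ring. Let $M$ be a finite projective module over a $p$-torsion free ring with a Frobenius lift $\varphi$. A \emph{normal decomposition} for a map $\Phi\colon\varphi^*M\to M$ is a decomposition $M=M_0\oplus M_1$ such that
\[
\Phi=\Psi\circ\varphi^*(1\oplus p)
\]
with $\Psi\colon\varphi^*M\to M$ an isomorphism. For the Dieudonn\'e module of a $p$-divisible group over a perfect ring, every decomposition in which $M_1$ lifts the Hodge filtration is normal.

We need the following case of \cite[Theorems 4.44 and 4.74]{AL}. The normal decompositions ensure that the crystal is admissible in the sense used there.

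\begin{thm}[Ansch\"utz--Le Bras]\label{T:AL}
Let $\mathcal N$ be a Dieudonn\'e crystal over an ind-smooth $\F_p$-algebra $Q_0$. Assume that $\mathcal N(\Acr(U))$ has a normal decomposition for every quasi-regular semiperfect $Q_0$-algebra $U$. Then $\mathcal N$ is the Dieudonn\'e crystal of a $p$-divisible group over $Q_0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:charp}]
Write $R_0=P/J$, where $P=\Z_p[x_i]$ and $J=(p,f_j)$; both index sets may be infinite. Let $D$ be the $p$-completion of $P[f_j^n/n!]\subset P[1/p]$. With the ideal generated by $p$ and the $f_j^n/n!$ for $n\geq1$, it is a thickening which maps to every thickening. The derivations $\partial_i=\partial/\partial x_i$ extend to $D$, and $x_i\mapsto x_i^p$ extends to a Frobenius lift $\varphi$ on $D$.

Put $E=\E(D)$. Any two morphisms from $D$ to a thickening factor through the completed divided power polynomial ring over $D$ in variables $s_i$, by $x_i\mapsto x_i$ and $x_i\mapsto x_i+s_i$. The linear terms of the resulting stratification on $E$ are operators $\nabla_i$ satisfying the Leibniz rule. For each $e\in E$, the elements $\nabla_i(e)$ tend to $0$ as $i$ leaves finite sets. The cocycle condition says that the stratification is the Taylor series of the $\nabla_i$. Consequently the functor $\E\mapsto(E,\Phi,\nabla)$ is fully faithful.

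The connection on $\varphi^*E$ is given by
\begin{equation}\label{eq:pull}
\nabla_i^\varphi(1\otimes e)=px_i^{p-1}\otimes\nabla_i(e),
\end{equation}
and $\Phi$ is an isomorphism from $(\varphi^*E,\varphi^*\Phi,\nabla^\varphi)$ to $(E,\Phi,\nabla)$.

\smallskip
\emph{Step 1: an integral structure on $E$.}
We show that $E=M[1/p]$ for a finite projective $D$-module $M$ which is stable under $\Phi$ and all $\nabla_i$, and has a normal decomposition.

The ring $D_\infty=\varinjlim_\varphi D$ is $p$-torsion free and henselian along $p$. The map $D\to W(\ol{R_0})$, $x_i\mapsto[x_i]$, identifies the reduced quotients of $D/p$ and $R_0$. Hence it identifies the $p$-completion of $D_\infty$ with $W(\ol{R_0})$. By Beauville--Laszlo gluing, $\ol M$ comes from a finite projective $D_\infty$-lattice in $E\otimes_DD_\infty$. Lift a splitting of the Hodge filtration of $\ol M/p$ to this lattice. The lift is a normal decomposition, as can be checked after completion.

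These data descend to some $(\varphi^n)^*E\cong E$, which gives $M$ with a normal decomposition. For some $c\geq0$ we have $\nabla_iM\subset p^{-c}M$ for all $i$. By \eqref{eq:pull}, replacing $M$ by $(\varphi^c)^*M$ makes it stable under the $\nabla_i$.

\smallskip
\emph{Step 2: lifting the Frobenius.}
Let $Q$ be the henselization of $P$ along $J$. Take new variables $y_j$, put $z_j=f_j-y_j$, and let $\wt D$ be the $p$-completion of the divided power polynomial ring over $Q$ in the $z_j$. It is the completed divided power envelope of
\[
Q[y_j]\to Q/p,\qquad y_j\mapsto f_j.
\]
Let $u$ run over all the coordinates $x_i$ and $y_j$. The ring $\wt D$ carries the derivations $\partial_u$ and the Frobenius lift $\varphi(u)=u^p$.

Sending every $y_j$ to $0$ defines a surjection $q\colon\wt D\to D$. It is a morphism of thickenings over $Q/p\to R_0$, and it commutes with $\varphi$ and with the $\partial_{x_i}$. Its kernel is contained in the kernel of $\wt D\to\ol{R_0}$. The latter ideal is henselian, because $\wt D$ is $p$-complete, $\wt D/p\to Q/p$ has nil kernel, and $Q$ is henselian along $J$. So $(\wt D,\ker q)$ is a henselian pair.

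We may therefore lift $M=M_0\oplus M_1$ and $\Psi$ to a finite projective module $\wt M=\wt M_0\oplus\wt M_1$ over $\wt D$ and an isomorphism $\wt\Psi$. Put
\[
\wt\Phi=\wt\Psi\circ\varphi^*(1\oplus p),\qquad \wt\Phi'=\varphi^*(p\oplus1)\circ\wt\Psi^{-1}=p\wt\Phi^{-1}.
\]

\smallskip
\emph{Step 3: lifting the connection.}
Realize $\wt M_0$ and $\wt M_1$ as summands of free modules and project the trivial connections. This gives operators $\nabla^0_u$ on $\wt M$ which satisfy the Leibniz rule and preserve the decomposition. Their pullbacks, defined as in \eqref{eq:pull}, commute with $\varphi^*(1\oplus p)$. Hence
\[
c_u=\wt\Phi\circ(\nabla_u^0)^\varphi\circ\wt\Phi^{-1}-\nabla^0_u
\]
lies in $\End(\wt M)$. Each element of $\wt D/p^n$ is killed by almost all $\partial_u$, so $c_u\to0$. For $N\in\End(\wt M)$, the map $\wt\Phi$ is horizontal for $\nabla^0_u+N$ if and only if
\begin{equation}\label{eq:AS}
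N=c_u+u^{p-1}\,\wt\Phi\circ\varphi^*N\circ\wt\Phi'.
\end{equation}

We claim that $q$ induces a bijection between the solutions of \eqref{eq:AS} over $\wt D/p^n$ and over $D/p^n$. Suppose that $N$ is a solution modulo $p^n$, where $n\geq0$. Then $N+p^nN'$ is a solution modulo $p^{n+1}$ exactly when $N'$ satisfies an equation of the same shape modulo $p$, with another constant term. Modulo $p$, the term $\varphi^*N'$ is linear in the $p$-th powers of the coordinates of $N'$. So this equation defines an affine \'etale scheme over $\wt D/p$. Since $D$ is $p$-torsion free, its base change describes the same lifting problem over $D$. The claim follows by induction from the henselian property.

Over $D$, equation \eqref{eq:AS} has a solution for each $u$. For $u=x_i$ we take $\nabla_i-q(\nabla_u^0)$, using Step 1. For $u=y_j$ we take $q(c_u)$, which works because $q(u)=0$. These solutions tend to $0$. Let $N_u$ be their unique lifts to solutions over $\wt D$. For each $n$ and almost all $u$, uniqueness gives $N_u\equiv0\bmod p^n$. So the operators $\nabla_u=\nabla_u^0+N_u$ form a connection on $\wt M$ for which $\wt\Phi$ and $\wt\Phi'$ are horizontal.

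For $u\ne v$, the linear map $K=[\nabla_u,\nabla_v]$ satisfies
\[
K=p(uv)^{p-1}\,\wt\Phi\circ\varphi^*K\circ\wt\Phi'.
\]
Thus $K$ is divisible by every power of $p$, and the connection is integrable. The operators $\nabla_u^\varphi$ are locally nilpotent on $\varphi^*\wt M/p$, by \eqref{eq:pull} and because the $\partial_u$ are locally nilpotent on $\wt D/p$. The horizontal exact sequence
\[
\varphi^*\wt M/p\xrightarrow{\wt\Phi}\wt M/p\xrightarrow{\wt\Phi'}\varphi^*\wt M/p
\]
now shows that the connection is topologically quasi-nilpotent.

\smallskip
\emph{Step 4: conclusion.}
Crystals correspond to modules with an integrable, topologically quasi-nilpotent connection; see \cite[Tag 07JH]{SP}, whose proof applies to ind-\'etale algebras over polynomial rings. So $\wt M$ defines a Dieudonn\'e crystal $\mathcal N$ over $Q/p$.

Let $U$ be a quasi-regular semiperfect $Q/p$-algebra. Sending each coordinate $u$ to the Teichm\"uller lift of a preimage in $U^\flat$ gives a $\varphi$-equivariant morphism $\wt D\to\Acr(U)$. Hence $\mathcal N(\Acr(U))$ has a normal decomposition. By Theorem \ref{T:AL}, $\mathcal N$ comes from a $p$-divisible group over $Q/p$. Let $Y$ be its pullback to $R_0$. The value of $\D(Y)$ on $D$, with its Frobenius and connection, is the pullback of $\wt M$ along $q$. This is $(M,\Phi,\nabla)$, so $\E(Y)\cong\E$.
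\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

Throughout this section, $R$ is $p$-root closed.

\subsection{Descent of models}

Let $(\E,\Fil)$ be a filtered $F$-isocrystal over $R$. Let $B$ be a $p$-complete $R$-algebra which is $p$-torsion free or perfect. A \emph{model} of $\E$ over $B$ is a $p$-divisible group $X$ over $B$ with an isomorphism $\E(X)\cong\E_B$, which must respect the filtrations in the $p$-torsion free case. Over test rings and perfect rings, models have no nontrivial automorphisms.

\begin{thm}\label{T:models}
Suppose that we are given a model $X_S$ over every test ring $S$ over $R$, compatibly with base change, and a model $\ol X$ over $\ol R$. Assume that $X_S$ and $\ol X$ give isomorphic models over $\ol S$ for every $S$. Then some model over $R$ induces all of them.
\end{thm}

By Theorem \ref{T:charp}, we can fix an isomorphism $\E\cong\E(Y)$ with $Y\in\BT(R/p)$. We lift $Y$ to $R$ by \cite[Th\'eor\`eme 4.4]{Illusie}. For a $p$-complete $R$-algebra $B$, let $\M(B)$ be the set of isomorphism classes of pairs $(X,\rho)$, where $X\in\BT(B)$ and $\rho$ is a quasi-isogeny from $Y_{B/p}$ to $X_{B/p}$. Then $\M(B)=\lim_n\M(B/p^n)$.

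If $p$ is nilpotent in $B$, then $\rho$ lifts uniquely to $B$. The pairs for which $p^r\rho$ and $p^r\rho^{-1}$ are isogenies over $B$ correspond to the finite locally free subgroups of $Y[p^{2r}]_B$. So on such algebras, $\M$ is an increasing union of functors represented by separated $R$-schemes of finite presentation; compare \cite[Chapter 2]{RZ}.

\begin{lem}\label{L:equalizer}
Let $A\to B$ and $d_0,d_1\colon B\to B'$ be maps of $p$-complete $R$-algebras such that $d_0$ and $d_1$ agree on $A$. Put $d=d_0-d_1$. For a fixed $c\ge0$, consider the following conditions, the first two for all $n\geq0$.
\begin{enumerate}
\item[(a)] An element of $A$ which maps into $p^{n+c}B$ lies in $p^nA$.
\item[(b)] If $b\in B$ and $db\in p^{n+c}B'$, then $b$ is congruent modulo $p^nB$ to an element of $A$.
\item[(c)] The topological space $\Spec A/p$ is the coequalizer of $\Spec B'/p\rightrightarrows\Spec B/p$.
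\end{enumerate}
Under \textup{(a)}, the map $\M(A)\to\M(B)$ is injective. Under all three conditions, $\M(A)$ is the equalizer of $\M(B)\rightrightarrows\M(B')$.
\end{lem}

\begin{proof}
An injective ring map induces an injection on the points of a separated scheme. By (a), the image of $A$ in $B/p^{n+c}$ surjects onto $A/p^n$. This gives the first assertion.

Let $A_n$ be the equalizer of $B/p^n\rightrightarrows B'/p^n$. Conditions (a) and (b) give ring maps $A_{n+2c}\to A/p^n$, which invert $\{A/p^n\}\to\{A_n\}$ as a map of pro-rings. So $\M(A)=\lim_n\M(A_n)$.

For $n>c$, the kernel of $A/p^n\to A_n$ is nilpotent, and the map is surjective modulo nilpotents. Hence, by (c), $\Spec A_n$ is the topological coequalizer of $\Spec B'/p^n\rightrightarrows\Spec B/p^n$. The formation of $A_n$ commutes with inverting an element of $A$. Therefore $\Spec A_n$ is also the coequalizer in schemes. It follows that $\M(A_n)$ is the equalizer of $\M(B/p^n)\rightrightarrows\M(B'/p^n)$, and we pass to the limit.
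\end{proof}

\begin{proof}[Proof of Theorem \ref{T:models}]
By Theorem \ref{T:known}, the given models define elements $m_S\in\M(S)$ and $\ol m\in\M(\ol R)$. Call $m\in\M(B)$ \emph{good} if it pulls back to $m_S$ along every $R$-algebra map from $B$ to a test ring $S$, and has the same image as $\ol m$ in $\M(\ol B)$. Good elements are stable under base change, and $m_S$ and $\ol m$ are good.

It is enough to find a good element $(X,\rho)\in\M(R)$. Indeed, $\rho$ then gives an isomorphism $\E(X)\cong\E$, which respects the filtrations because it does so over a test cover.

\smallskip
\emph{Step 1: every perfectoid $R$-algebra $A$ has a unique good element.}
Let $A\to S$ be a test cover and put $B=S\times\ol A$. Then $A\to B$ is a $p$-complete arc-cover. Its completed \v Cech complex
\[
0\to A\to B\xrightarrow{d}B'\xrightarrow{d}B''
\]
consists of perfectoid rings and is exact, by \cite[Theorem 1.2]{Ito} or \cite[Proposition 8.10]{Prisms}. Perfectoid rings are reduced, so their $p$-power torsion is killed by $p$.

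We check the conditions of Lemma \ref{L:equalizer} with $c=1$. If $p^{n+1}b\in A$, then $d(pb)=0$, so $pb\in A$. This is (a). If $db=p^{n+1}b'$, then $d(pb')=0$, so $pb'=db_1$ for some $b_1\in B$, and $b-p^nb_1\in A$. This is (b). Condition (c) holds because the factor $\ol A$ gives a continuous section of $\Spec B/p\to\Spec A/p$.

Uniqueness follows. The element $(m_S,\ol m)\in\M(B)$ is good, so its two pullbacks to $B'$ agree by uniqueness. It therefore descends to $m_A\in\M(A)$. For any map $A\to S'$ to a test ring, the test cover $S\times S'$ yields the same $m_A$. So $m_A$ is good.

\smallskip
\emph{Step 2: descent to a finite cover.}
Let $A$ be the perfectoid completion of $\varinjlim R_L$ in Lemma \ref{L:tower}, and write $m_A=(X_A,\rho)$. By finite presentation, $m_A$ modulo $p^2$ comes from a pair $(X_2,\rho)\in\M(R_L/p^2)$ for some $L$.

Put $H=\D(X_2)(R_L)$, so that $\rho$ identifies $H[1/p]$ with $\E(R)\otimes L$. Choose a decomposition $H=H_0\oplus H_1$ in which $H_1$ lifts the Hodge filtration of $X_2$. The Hodge filtration of $X_A$ in $H\otimes A$ is the graph of a map
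\[
u\colon H_1\otimes A\to p^2H_0\otimes A.
\]
After inverting $p$ this graph is $\Fil\otimes A[1/p]$, since that is true over a test cover of $A$.

In particular, the projection $\Fil\otimes L\to H_1[1/p]$ becomes an isomorphism over $A[1/p]$. Every maximal ideal of the Banach algebra $L$ is the kernel of a continuous map to some $C$, and such a map extends to $A[1/p]$. So the projection is an isomorphism over $L$, and $u$ is defined over $L$. As $L\cap p^2A=p^2R_L$, the map $u$ comes from a map $H_1\to p^2H_0$.

The divided powers on $(p^2)$ are topologically nilpotent, also for $p=2$. By Grothendieck--Messing theory \cite{Messing}, the graph of $u$ defines a lift of $X_2$ to $R_L$ whose base change to $A$ is $X_A$. We obtain $m_L\in\M(R_L)$ mapping to $m_A$. It is good, because maps from $R_L$ to test rings extend to $A$, and $\ol{R_L}\to\ol A$ is injective.

\smallskip
\emph{Step 3: descent to $R$.}
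Put $B=R_L\times\ol R$ and $B'=R_{L\otimes L}\times\ol{R_L}$, where the tensor product is over $R[1/p]$. Define
\[
d_0(b,r)=(b\otimes1,\ol b),\qquad d_1(b,r)=(1\otimes b,r).
\]
Let $N$ be the rank of $L$ and put $c=v_p(N)+1$. We check Lemma \ref{L:equalizer} for $R\to B\rightrightarrows B'$. A test cover of $R_L$ is a test cover of $R$, so (a) follows from Lemma \ref{L:root}. Condition (c) holds because the second factor of $B'$ identifies each point of $\Spec R_L/p$ with its image in $\Spec\ol R$.

For (b), suppose that $d(b,r)\in p^{n+c}B'$. Then $\ol b=r$ in $\ol{R_L}$. Applying the trace $L\otimes L\to L$ gives $Nb-\Tr(b)\in p^{n+c}R_L$. So the element $a=\Tr(b)/N$ of $R[1/p]$ satisfies $b-a\in p^{n+1}R_L$. It lies in $R_L$, and its image in $\ol{R_L}$ is $r$. By Lemma \ref{L:root}, we have $a\in R$ and $\ol a=r$ in $\ol R$. This proves (b).

A test cover of $R_{L\otimes L}$ satisfies (a), again by Lemma \ref{L:root}. So this ring has at most one good element, and the two pullbacks of $(m_L,\ol m)$ to $B'$ agree. Hence $(m_L,\ol m)$ descends to an element of $\M(R)$. It is good because maps from $R$ to test rings extend to $R_L$.
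\end{proof}

\subsection{Homomorphisms}

\begin{lem}\label{L:hom}
Let $X,X'\in\BT(R)$. Suppose that we are given homomorphisms $f_S\colon X_S\to X'_S$, natural in the test ring $S$, and a homomorphism $\ol f$ over $\ol R$ which agrees with $f_S$ over every $\ol S$. Then they are induced by a unique homomorphism $X\to X'$.
\end{lem}

\begin{proof}
By Lemma \ref{L:sections}, the $f_S$ come from a homomorphism over $R[1/p]$. On the coordinate rings of the $p^n$-torsion, it is an element of $H[1/p]$ for a finite projective $R$-module $H$. This element is integral over a test cover $S$, and its reduction to $\ol S$ is defined over $\ol R$. It lies in $H$ by Lemma \ref{L:root} (2).
\end{proof}

A thickening of $R/p$ need not embed into thickenings of test rings. So the next lemma needs an argument, and we derive it from the descent theorem itself.

\begin{lem}\label{L:null}
Let $X,X'\in\BT(R)$. A morphism of $F$-isocrystals $g\colon\E(X')\to\E(X)$ which vanishes over $S/p$ for every test ring $S$ is zero.
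\end{lem}

\begin{proof}
Write $\E=\E(X)$ and $\E'=\E(X')$. By Lemma \ref{L:root}, $g$ vanishes on the thickenings $R$ and $W(\ol R)$, and $R'=\widehat{R[s]}$ is $p$-root closed.

Put $h=\sum_{n\ge0}s^{p^n}$. Its derivative $h'$ lies in $\widehat{\Z_p[s]}$, although $h$ does not. For the Frobenius lift $s\mapsto s^p$, the formulas
\[
\varphi e_1=e_1,\quad\varphi e_2=e_2-se_1,\quad\nabla e_1=0,\quad\nabla e_2=h'e_1\,ds
\]
define an $F$-isocrystal $\mathcal U$ over $\F_p[s]$, an extension of the unit object by itself. Over $R'/p$, push out the extension $\E'\otimes\mathcal U$ along $g$ to get
\[
0\to\E\to\mathcal F\to\E'\to0.
\]
This extension splits canonically wherever $g$ vanishes. In particular, we may give $\mathcal F(R')$ the direct sum filtration, and then $X\times X'$ is a model of $\mathcal F$ over $\ol{R'}$ and over all test rings. By Theorem \ref{T:models}, $\mathcal F$ has a model over $R'$ inducing these. By Lemma \ref{L:hom}, its underlying group is $(X\times X')_{R'}$. Thus $\mathcal F$ is isomorphic to a pullback from $R/p$.

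Let $B$ be a thickening of $R/p$. It follows that $\mathcal F(\widehat{B[s]})$ is generated by sections which are horizontal in the direction of $s$. On the other hand, this module is $(\E(B)\oplus\E'(B))\otimes_B\widehat{B[s]}$, with
\[
\nabla_s(e,e')=(\partial_se+h'g(e'),\,\partial_se').
\]
If $(e,e')$ is horizontal, then $e'$ and the formal series $e+h\,g(e')$ are constant in $s$. The coefficients of $e$ tend to $0$, so $g(e')=0$. These elements $e'$ generate $\E'(B)$, and hence $g=0$.
\end{proof}

\subsection{Proofs of Theorems \ref{T:main} and \ref{T:descent}}

\begin{proof}[Proof of Theorem \ref{T:main}]
The functor $X\mapsto\V(X)$ is faithful since $R$ is $p$-torsion free. Let $(f_T,f_\E)\colon\V(X)\to\V(X')$ be a morphism. Proposition \ref{P:test} gives homomorphisms $f_S$ over the test rings. So $f_\E$ preserves the Dieudonn\'e lattices over $\ol S$. Taking a test cover, we see that it preserves them over $\ol R$, and it defines $\ol f$ by Theorem \ref{T:known} (1). Lemma \ref{L:hom} gives $f\colon X\to X'$ inducing $f_T$, and $\E(f)=f_\E$ by Lemma \ref{L:null}. Thus the functor is full.

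Let $\V$ be specializable. Propositions \ref{P:test} and \ref{P:lattice} and Theorem \ref{T:known} (1) provide models $X_S$ and $\ol X$ as in Theorem \ref{T:models}. Let $X$ be a model over $R$ inducing them. The isomorphisms $T_pX(S)\cong T(S)$ are natural in $S$ and compatible with $\alpha$. By Lemma \ref{L:sections}, they come from an isomorphism of local systems. Therefore $\V\cong\V(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:descent}]
Test rings and perfect rings are perfectoid, and a perfectoid ring $A$ embeds into $S\times\ol A$ for any test cover $S$. So full faithfulness follows from Lemma \ref{L:hom}. The stated condition is clearly necessary.

If it holds, Theorem \ref{T:models} gives $X\in\BT(R)$ with isomorphisms of models $X\otimes_RA\cong X_A$ whenever $A$ is a test ring or a perfect ring. They are unique, hence natural. For a general perfectoid $A$, we get an isomorphism over the $p$-complete arc-cover $B=S\times\ol A$. Its two pullbacks to $B\widehat\otimes_AB$ agree, by the embedding just mentioned. It descends to $A$ by \cite[Corollary 4.2]{Ito}, and the same embedding shows that the result is natural in $A$.
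\end{proof}

\section{The specializability condition}\label{S:spec}

\subsection{Proof of Corollary \ref{C:main}}

An \emph{admissible blow-up} $Z\to\Spec R$ is the blow-up of a finitely generated ideal containing a power of $p$. Every point $x$ of $R$ lifts uniquely to $Z$, so a pair $(x,\sigma)$ defines a $\kappa$-point of $Z$.

\begin{prop}\label{P:blowup}
For every minuscule crystalline local system over $R$, there is an admissible blow-up $Z$ such that $M_{x,\sigma}$ depends only on the induced $\kappa$-point of $Z$.
\end{prop}

\begin{proof}
Take $S^+$ and $M^+$ as in the proof of Proposition \ref{P:lattice}. After extending $V$ and $\kappa$, every pair $(x,\sigma)$ factors through $S^+$. Finitely generated ideals of $S^+$ are principal, so $\Spec S^+$ maps uniquely to each $Z$.

In $\Spec(\ol{S^+}\otimes_{\ol R}\ol{S^+})$, the two pullbacks of $M^+$ differ on a quasi-compact open set $\Omega$. The two maps to $Z$ agree on a closed set $\Sigma_Z$, and these closed sets form a filtered family. By quasi-compactness, it suffices to show that $\Omega$ does not meet $\bigcap_Z\Sigma_Z$.

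By Lemma \ref{L:lift}, we must compare two pairs $(x,\sigma)$ and $(x',\sigma')$ which define the same $\kappa$-point of every $Z$. After localizing $V$ and $V'$, we may assume that $\sigma$ and $\sigma'$ are local. Consider the blow-ups of the ideals $(a,b,p^n)$. They show that $x$ and $x'$ induce the same valuation on $R$, and that $\sigma$ and $\sigma'$ agree on its valuation ring $V_0$. The ring $V\otimes_{V_0}V'$ is $p$-torsion free and maps to $\kappa$. By Lemma \ref{L:lift}, the two pairs have a common extension. Hence $M_{x,\sigma}=M_{x',\sigma'}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
By Theorem \ref{T:main}, we only have to examine specializability. Let $Z$ be as in Proposition \ref{P:blowup}. Apply Proposition \ref{P:lattice} to the $p$-completions of the affine opens of $Z$. This gives a Dieudonn\'e lattice $M_Z$ on the perfection of $Z_{\F_p}$ whose fibers are the $M_{x,\sigma}$.

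(1) Since $R$ is integrally closed in $R[1/p]$, we have $\Gamma(Z,\O_Z)=R$. So the fibers of $Z\to\Spec R$ are geometrically connected \cite[Tag 03H2]{SP}. On a geometric fiber in characteristic $p$, the lattice $M_Z$ is a bounded family of Dieudonn\'e lattices in one isocrystal $N$. By duality, we may assume that they have dimension $\le1$.

Such a lattice is the sum of its \'etale part and its connected part. The first corresponds to a $\Z_p$-lattice in $N^{\varphi=1}$. The second is unique up to a power of $\varphi$. So only finitely many lattices occur at closed points of the fiber. Each occurs on a closed subset, and these disjoint subsets cover the fiber. By connectedness, the family is constant.

(2) The condition is necessary. Conversely, let $k$ be the residue field of $K$. The two pullbacks of $M_Z$ differ on an open subset of the finite type $k$-scheme $(Z\times_RZ)_k$. If this subset is nonempty, it has a $k^{\mathrm{alg}}$-point. Since $Z$ is flat over $\O_K$, both components of that point lift to $\O_{K^{\mathrm{alg}}}$. The two lifts violate the condition.
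\end{proof}

\begin{rem}
By Proposition \ref{P:blowup}, specializability is automatic over a discrete valuation ring, which explains its absence from Theorem \ref{T:classical}. In general, Theorem \ref{T:main} applies to the completed affine opens of the normalization of $Z$ in $\Spec R[1/p]$, and the resulting groups glue. For smooth $R$, the existence of a $p$-divisible group after a blow-up was raised as a question in the introduction of \cite{DLMS}.
\end{rem}

\subsection{Two examples}

The counterexamples in \cite{VZ, DLMS} show that specializability is a real restriction. The first example below shows that $p$-root closedness cannot be omitted from Theorem \ref{T:main}.

\begin{ex}
Let $K/\Q_p$ be finite and totally ramified of degree $>1$, with uniformizer $\pi$, and put $R=\Z_p+p\O_K$. Let $X$ be the deformation of $\mu_{p^\infty}\times\Q_p/\Z_p$ over $\O_K$ with Serre--Tate parameter $1+\pi$. The $F$-isocrystal of $X$ is constant, and $R$ and $\O_K$ have the same test rings and points. So $\V(X)$ defines a specializable object over $R$. By Tate's theorem \cite{Tate}, a $p$-divisible group over $R$ with the same Tate module would be a deformation with parameter $1+\pi$. This is impossible, since $1+\pi\notin R$.
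\end{ex}

Over a smooth base, crystallinity can be tested at classical points \cite{GY}. Over a normal base, the $F$-isocrystal in Theorems \ref{T:main} and \ref{T:descent} cannot be replaced by such a test.

\begin{ex}\label{E:cone}
Let $k$ be an algebraic closure of $\F_p$. Let $E\subset\mathbb P^2_{W(k)}$ be the canonical lift of an ordinary elliptic curve, with equation $f(u,v,w)=0$. Choose the line $w=0$ transversal to $E_k$, and put
\[
R=\widehat{W(k)[u,v]}/(f(u,v,p)).
\]
This hypersurface is regular away from $\mathfrak m=(u,v,p)$, and hence normal. The blow-up $Z$ of $\mathfrak m$ is regular. It maps to $E$ by $(u:v:p)$, and the exceptional curve maps isomorphically onto $E_k$.

The subgroup $\Q_p/\Z_p\subset E[p^\infty]$ gives line bundles $\mathcal L_n$ of degree $0$ with $\mathcal L_0=\O$ and $\mathcal L_{n+1}^{\otimes p}\cong\mathcal L_n$, such that $\mathcal L_1|_{E_k}$ is nontrivial. They define compatible $\mu_{p^n}$-torsors, and so an extension $G$ of $\Q_p/\Z_p$ by $\mu_{p^\infty}$ over $Z$. Let $T$ be its Tate module over $R[1/p]$.

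Since $Z$ is proper over $R$, the local system $T$ extends to a $p$-divisible group over every $p$-torsion free valuation ring over $R$. It also comes from an object of $\lim_A\BT(A)$. Indeed, for a perfectoid ring $A$, the groupoids of $\mu_{p^n}$-torsors over $A$ and over $A[1/p]$ are equivalent \cite[Theorem 9.4]{Prisms}.

Suppose that $T=T_pX$ with $X\in\BT(R)$. By Tate's theorem, $X\cong G$ over $U=\Spec R\setminus\{\mathfrak m\}$. Now $\mathcal L_1$ is a summand of $\O_{G[p]}$, so $\Gamma(U,\mathcal L_1)$ is a summand of the projective $R$-module $\O(X[p])$. Thus, up to a multiple of the exceptional curve, $\mathcal L_1$ is pulled back from $\Spec R$. Comparing degrees on $E_k$ shows that the multiple is $0$. So $\mathcal L_1|_{E_k}$ is trivial, a contradiction.
\end{ex}

\end{document}
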